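\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\tZ}{\tilde Z}
\newcommand{\tu}{\tilde u}
\newcommand{\tih}{\tilde h}

\begin{document}
\title{The energy estimate characterizes the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

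\begin{abstract}
We prove that the energy estimate of Gon\c calves and Jara determines the solution of the KPZ equation on the real line, without time reversal and without stationarity. This settles their uniqueness conjecture and gives well-posedness for general initial data, including the narrow wedge. The estimate says that the mollified nonlinearity converges at rate $\e^{1/2}$. We show that any rate $\e^a$ with $a>2-\sqrt3$ is enough, and that this exponent cannot be lowered. On the circle we also construct a stationary solution of the Burgers martingale problem with white noise marginals which is not the Cole--Hopf solution.
\end{abstract}

\section{Introduction}

This paper is concerned with the uniqueness of weak solutions to the Kardar--Parisi--Zhang (KPZ) equation on $\R$,
\begin{equation}\label{KPZ}
\dd h_t=\Delta h_t\,\dd t+((\partial_xh_t)^2-\infty)\,\dd t+\sqrt2\,\dd W_t,
\end{equation}
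where $W$ is a space-time white noise, and to the stochastic Burgers equation for $u=\partial_xh$,
\begin{equation}\label{SBE}
\dd u_t=\Delta u_t\,\dd t+\partial_xu_t^2\,\dd t+\sqrt2\,\partial_x\dd W_t.
\end{equation}
Since the work of Bertini and Giacomin \cite{BG} the relevant solution is known to be, up to a constant drift, the logarithm of the solution to the stochastic heat equation
\begin{equation}\label{SHE}
\dd Z_t=\Delta Z_t\,\dd t+\sqrt2\,Z_t\,\dd W_t.
\end{equation}
We ask what has to be known about a weak solution of \eqref{KPZ} in order to identify it with this Cole--Hopf solution.

Gon\c calves and Jara \cite{GJ14} proposed an answer. Their \emph{energy solutions} have white noise marginals, solve a martingale problem, and satisfy an \emph{energy estimate}: the time integral of the nonlinearity, mollified at scale $\e$, converges in mean square at rate $\e^{1/2}$. They showed that such processes arise from particle systems and conjectured that they are unique, although they also voiced doubts about this. Gubinelli and Jara \cite{GJ13} added the requirement that the time-reversed process solves a martingale problem as well. Gubinelli and Perkowski \cite{GP18}, building on an argument of Funaki and Quastel \cite{FQ}, proved that solutions in this stronger sense are unique and equal to $\log Z_t+t/12$. They left open whether time reversal can be omitted \cite[Remark 2.8]{GP18}, and how to treat initial data that are singular with respect to the invariant measure.

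Later extensions remain tied to that measure. They assume absolute continuity with respect to the stationary process \cite{GP17}, or the bound which time reversal provides for \emph{all} additive functionals \cite{GP20,GPP}. Current convergence proofs still verify the reversed equation, see for example \cite{GRS}. Yang \cite{Y} reaches continuous initial data on the circle by approximation and comparison. The pathwise theories \cite{H,GIP,PR} allow general data, but their uniqueness statements concern solutions with a prescribed local expansion.

Here we show that the energy estimate alone suffices. Every continuous adapted process which satisfies it locally is a Cole--Hopf solution, and conversely (Theorem \ref{main}). In particular the conjecture of \cite{GJ14} holds (Theorem \ref{burgers}). We also determine how much of the estimate is needed: rate $\e^a$ gives uniqueness for $a>2-\sqrt3\approx0.268$, and in general does not for $a<2-\sqrt3$ (Theorem \ref{sharp}). Finally, stationarity is no substitute for a rate (Theorem \ref{stat}). We do not decide the case $a=2-\sqrt3$. The first counterexample is built for one particular mollifier along dyadic scales, and the second one on the circle.

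For uniqueness we subtract from $h$ the stationary solution driven by the same noise, which is where we use \cite{GP18}. A similar splitting appears in \cite{Y}. The difference $w$ solves an equation without white noise term. Playing the energy estimate against the regularity of $w$, and using the sign of the square, we raise that regularity in $L^1$ from $0$ to $3/2-$. The iteration has no fixed point exactly when $a>2-\sqrt3$. No Boltzmann--Gibbs principle for $h$ is needed. The counterexamples use convex integration \cite{DLS}, which has been applied to singular fluid equations in \cite{HZZ} and to finite-dimensional Fokker--Planck equations in \cite{Lu}, among other works. In our constructions the perturbation resonates with the small scales of the solution itself.

Section \ref{s:def} contains the definitions and results, and Section \ref{s:tools} some tools. Well-posedness is proved in Section \ref{s:proof} and the optimality of the exponent in Section \ref{s:sharp}. The stationary example is in Appendix \ref{s:app}.

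\paragraph{Notation} We write $U=(0,\infty)\times\R$, $\partial=\partial_x$, $\cL=\partial_t-\Delta$, $\cL^*=-\partial_t-\Delta$, $\xi=\partial_tW$, and $p_t$ for the heat kernel of $\cL$. H\"older regularity refers to the parabolic distance $|(t,x)|=|t|^{1/2}+|x|$. For $\eta\in C_c^\infty(\R^2)$ let $\eta_\ell(t,x)=\ell^{-3}\eta(t/\ell^2,x/\ell)$. We fix an even probability density $\sigma\in C_c^\infty((-1,1))$ and put $\sigma_q=q^{-1}\sigma(\cdot/q)$. Scales $\e,\delta,\ell,q,r$ are small numbers of the form $2^{-n}$ unless stated otherwise. The notation $X\ls\e^{\theta-}$ means $X\ls\e^{\theta-\kappa}$ for every $\kappa>0$. Pathwise estimates hold on every compact subset of $U$, with almost surely finite constants that depend on the set. The norm $\|\cdot\|$ is the $L^1$ norm on such a set, which may be enlarged from line to line.

\section{Energy solutions and their order}\label{s:def}

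\subsection{KPZ equation}

Let $\int\rho=1$, where $\rho$ is either compactly supported and of bounded variation (for example $1_{[0,1]}$) or a Schwartz function. Put $\rho_\e=\e^{-1}\rho(\cdot/\e)$. In the second case we cut $\rho_\e$ off at a distance $\e^{1-o(1)}$ and restore its integral. If the $o(1)$ decays slowly enough, this changes the mollification of a field of polynomial growth by less than any power of $\e$. In both cases $\rho_\e$ is bounded in $L^1$, its derivative has total variation $\ls\e^{-1}$, and its support has radius $\ls\e^{1-}$. We write $f^\e=\rho_\e*f$, with convolution in space.

Let $W$ be a space-time white noise in a filtration $(\cF_t)$, that is, $W(\varphi)$ is an $(\cF_t)$-Brownian motion with variance $t\|\varphi\|_{L^2}^2$ for every $\varphi\in L^2(\R)$. For a continuous adapted process $h$ on $U$ define the distribution
\[
\mathcal E^\e(h)=\cL h-\sqrt2\,\xi-\big((\partial h^\e)^2-\|\rho_\e\|_{L^2}^2\big).
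\]

\begin{definition}\label{def}
Let $a>0$. A continuous adapted process $h$ on $U$ is an \emph{energy solution of order $a$} to \eqref{KPZ} if for every $\eta\in C_c^\infty(\R^2)$, almost surely and on every compact set,
\begin{equation}\label{order}
\|\eta_\ell*\mathcal E^\e(h)\|\ls\e^a\ell^{-3/2}\qquad\text{for all small }\e\le\ell.
\end{equation}
\end{definition}

To compare this with \cite{GJ14}, let $B_{s,t}(\varphi)=h_t(\varphi)-h_s(\varphi)-\int_s^th_{t'}(\Delta\varphi)\dd t'-\sqrt2(W_t-W_s)(\varphi)$ be the drift, and let $B^\e_{s,t}(\varphi)=\int_s^t\la(\partial h_{t'}^\e)^2-\|\rho_\e\|_{L^2}^2,\varphi\ra\dd t'$. We say that $h$ satisfies the \emph{local energy estimate} if for every compact rectangle $K\subset U$ there are events $A$ of probability arbitrarily close to $1$ such that
\begin{equation}\label{GJ}
\E\big[1_A|B_{s,t}(\varphi)-B^\e_{s,t}(\varphi)|^2\big]\le C_{K,A}\,\e\,(t-s)\|\varphi\|_{L^2}^2
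\end{equation}
for all small $\e$, whenever $[s,t]\times\operatorname{supp}\varphi\subset K$.

\begin{lemma}\label{implies}
The local energy estimate implies \eqref{order} for all $a<1/2$.
\end{lemma}
\begin{proof}
Integration by parts in time writes $\eta_\ell*\mathcal E^\e(h)(z)$ as an integral, over a time interval of length $O(\ell^2)$, of increments of $B-B^\e$ tested against functions of $L^2$ norm $O(\ell^{-9/2})$. Hence $\E[1_A\|\eta_\ell*\mathcal E^\e(h)\|]\ls\e^{1/2}\ell^{-3/2}$. Multiply by $\e^{-a}\ell^{3/2}$ and sum over all dyadic $\e\le\ell$.
\end{proof}

An \emph{initial datum} is an $\cF_0$-measurable nonzero positive measure $Z_0$ with $\int e^{-cx^2}Z_0(\dd x)<\infty$ for all $c>0$. Examples are $e^{h_0(x)}\dd x$ with $h_0$ of subquadratic growth, and $\delta_0$. We say that $h$ \emph{starts from} $Z_0$ if $\la e^{h_t},\varphi\ra\to Z_0(\varphi)$ in probability as $t\downarrow0$ for all $\varphi\in C_c^\infty(\R)$, and almost surely
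\begin{equation}\label{growth}
\int_0^T\!\!\int_\R e^{2h_t(x)-cx^2}\dd x\,\dd t<\infty\qquad\text{for all }T,c>0.
\end{equation}

\begin{theorem}\label{main}
Let $a>2-\sqrt3$.
\begin{itemize}
\item[i)] If $h$ is an energy solution of order $a$, then $e^{h-t/12}$ is a weak solution of \eqref{SHE} on $U$.
\item[ii)] Let $Z$ be the mild solution of \eqref{SHE} with initial datum $Z_0$. Every energy solution of order $a$ that starts from $Z_0$ is indistinguishable from $\log Z+t/12$.
\item[iii)] Conversely, $\log Z+t/12$ starts from $Z_0$ and satisfies the local energy estimate.
\end{itemize}
\end{theorem}

So for $2-\sqrt3<a<1/2$ every initial datum has exactly one energy solution of order $a$. The proof occupies Sections \ref{s:map}--\ref{s:exist}. The next result is proved in Section \ref{s:sharp}.

\begin{theorem}\label{sharp}
There is a Schwartz function $\rho$ with the following property. For every $a<2-\sqrt3$ there are two energy solutions of order $a$ which are driven by the same noise, start from the same exponential of a two-sided Brownian motion, and have different laws.
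\end{theorem}

\begin{remark}[Parameters and locality]
Other coefficients in \eqref{KPZ}, with nonzero coupling, reduce to ours by rescaling $t$, $x$ and $h$. A finite time horizon makes no difference. The proof of i) is local: it applies on any open rectangle, after extending the noise independently outside. In particular i) holds on the circle.
\end{remark}

\subsection{Burgers equation}

For a process $u$ with trajectories in $C(\R_+,\mathcal S'(\R))$ put $\cA^\e_{s,t}(\varphi)=-\int_s^t\la(u_{t'}^\e)^2,\partial\varphi\ra\dd t'$. An energy solution in the sense of \cite{GJ14} satisfies the following conditions for all $\varphi\in\mathcal S(\R)$.
\begin{itemize}
\item[(a)] $u_t$ is a white noise for every $t$.
\item[(b)] $\E|\cA^\e_{s,t}(\varphi)-\cA^\delta_{s,t}(\varphi)|^2\le C_T\,\e(t-s)\|\partial\varphi\|_{L^2}^2$ for $\delta<\e$ and $s<t\le T$.
\item[(c)] With $\cA_t=\lim_{\e\to0}\cA^\e_{0,t}$, the process $M_t(\varphi)=u_t(\varphi)-u_0(\varphi)-\int_0^tu_s(\Delta\varphi)\dd s-\cA_t(\varphi)$ is a continuous martingale in the filtration of $u$, with quadratic variation $2t\|\partial\varphi\|_{L^2}^2$.
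\end{itemize}
We do not need the further bound on $\int u_s(\Delta\varphi)\dd s$ which is imposed in \cite{GJ14}.

\begin{theorem}\label{burgers}
If $u$ satisfies (a), (b) and (c), then $u=\partial\log Z$, where $Z$ solves \eqref{SHE} for a white noise $W$ with $M=\sqrt2\,\partial W$, and $\log Z_0$ is a primitive of $u_0$. In particular the law of $u$ is unique, and $u$ satisfies the time reversal condition of \cite{GJ13,GP18}.
\end{theorem}

We deduce this from Theorem \ref{main} in Section \ref{s:burgers}.

\subsection{The periodic case}

The question in \cite[Remark 2.8]{GP18} is phrased in terms of conditions i., ii.\ and iv.\ of \cite[Remark 2.7]{GP18}, which ask for convergence of $\cA^\e$ but not for a rate. On $\T=\R/\mathbb Z$ these conditions do not imply uniqueness.

\begin{theorem}\label{stat}
There is a strictly stationary process $u$ with trajectories in $C(\R_+,\mathcal S'(\T))$ such that every $u_t$ is a mean-zero white noise and, for all $\varphi\in C^\infty(\T)$:
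\begin{itemize}
\item[i)] for every $\rho$ as above, $\cA^\e_{0,\cdot}(\varphi)$ converges in $L^2(\P)$, uniformly on compacts, to a process $\cA(\varphi)$ of zero quadratic variation which does not depend on $\rho$;
\item[ii)] condition (c) holds.
\end{itemize}
The law of $u$ is not that of the energy solution of \cite{GP18}.
\end{theorem}

The construction is in Appendix \ref{s:app}.

\section{The stationary solution and the heat equation}\label{s:tools}

\subsection{The stationary solution}

We use the following facts about the mild solution of \eqref{SHE} with an initial datum $Z_0$, see \cite{CD,CK,AJRS}. It is continuous and strictly positive on $U$, it is a weak solution, it attains $Z_0$ in the sense above, and
\begin{equation}\label{mom}
\E[Z_t(x)^p\,|\,\cF_0]^{1/p}\le C_{p,T}\,(p_t*Z_0)(x),\qquad t\le T,\ p\ge2.
\end{equation}
Enlarge $\cF_0$ by an independent two-sided Brownian motion, and let $\tZ$ be the solution started from its exponential. Put $\tih=\log\tZ+t/12$ and $\tu=\partial\tih$.

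\begin{proposition}\label{ref}
For every $t$, $\tu_t$ is a white noise. The drift of $\tih$ satisfies, for $p\ge1$ and $0\le t-s\le1$,
\begin{equation}\label{refest}
\|B_{s,t}(\varphi)-B^\e_{s,t}(\varphi)\|_{L^p(\P)}\ls\e^{1/2}(t-s)^{1/2}\|\varphi\|_{L^2}.
\end{equation}
Moreover, almost surely $|\tih(z)-\tih(z')|\ls(1+|x|)|z-z'|^{1/2-}$ for $z=(t,x)$ and $z'$ in $[0,T]\times\R$ with $|z-z'|\le1$.
\end{proposition}
\begin{proof}
Almost-stationary energy solutions in the sense of \cite{GP18} exist by \cite{GJ14} and \cite[Remark 2.8]{GP18}. They equal $\log Z+t/12$ by \cite[Theorem 2.10]{GP18}, and they satisfy \eqref{refest} by \cite[Proposition 3.15]{GP18}. These statements only involve the joint law of $(\tZ,W)$, so they apply to $\tih$.

For a white noise $u$, a second chaos computation gives
\begin{equation}\label{static}
\|\la(u^\e)^2-\|\rho_\e\|_{L^2}^2,\varphi\ra\|_{L^p(\P)}\ls\e^{-1/2}\|\varphi\|_{L^2}.
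\end{equation}
With $\e\approx(t-s)^{1/2}$ we get $\|B_{s,t}(\varphi)\|_{L^p(\P)}\ls(t-s)^{3/4}\|\varphi\|_{L^2}$. Testing the equation with $\sigma_\e(x-\cdot)$ yields $\|\tih(z)-\tih(z')\|_{L^p(\P)}\ls|z-z'|^{1/2}$, uniformly in space. Kolmogorov's criterion and the Borel--Cantelli lemma finish the proof.
\end{proof}

In particular $\tih$ has every order $a<1/2$, it grows at most linearly in $x$, and $|\tu^\e|\ls\e^{-1/2-}$ on compacts.

\subsection{Schauder estimate}

Let $k_\ell(t,x)=\chi_0(t/\ell^2,x/\ell)p_t(x)1_{t>0}$, where $\chi_0\in C_c^\infty(\R^2)$ equals $1$ near the origin. Then $\cL k_\ell=\delta_0-\psi_\ell$ and $k_\ell-k_{\ell/2}=\ell^2\zeta_\ell$, with $\psi,\zeta\in C_c^\infty(\R^2)$ supported in $\{t\ge0\}$ and $\int\psi=1$. So for continuous $w$, locally,
\begin{equation}\label{LP}
w=\psi_r*w+\sum_{\ell\le r}\ell^2\zeta_\ell*\cL w.
\end{equation}

\begin{lemma}\label{schauder}
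Let $w$ be continuous and $\beta\in[0,2)\setminus\{1\}$. Assume $\|\eta_\ell*\cL w\|\ls\ell^{\beta-2}$ when $\eta$ is $\zeta$ or one of its derivatives of order at most two. Then $\|w-\psi_\ell*w\|\ls\ell^\beta$. Moreover $\|w(\cdot+z)-w\|\ls|z|^\beta$ if $\beta<1$, and $\|\partial w(\cdot+z)-\partial w\|\ls|z|^{\beta-1}$ if $\beta>1$. The same holds with local supremum norms.
\end{lemma}
\begin{proof}
The case $\beta=0$ is trivial. Otherwise, the derivative $\partial_t^i\partial^j$ of the $\ell$-th term in \eqref{LP} has norm $\ls\ell^{\beta-2i-j}$ for $i+j\le2$. Split the sum at $\ell\approx|z|$.
\end{proof}

\subsection{Chain rule and uniqueness for the heat equation}

Let $Y$ be continuous and adapted, and let $f\in L^1_{\rm loc}(U)$ be adapted. We say that $Y$ solves \eqref{SHE} \emph{with source} $f$ if
\begin{equation}\label{weak}
\la Y,\cL^*\varphi\ra=\sqrt2\int Y\varphi\,\dd W+\la f,\varphi\ra,\qquad\varphi\in C_c^\infty(U).
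\end{equation}
Weak solutions are those with $f=0$. By mollification in space and It\^o's product rule, \eqref{weak} extends to adapted smooth $\varphi$ supported in a fixed compact set.

\begin{lemma}\label{chain}
Let $v=(v^1,\dots,v^d)$ be continuous and adapted with $\partial v\in L^2_{\rm loc}(U)$. Assume that $\tZ v^i$ solves \eqref{SHE} with source $\tZ f^i$. Then for smooth $F$, the process $\tZ F(t,v)$ solves \eqref{SHE} with source
\[
\tZ\Big(\partial_tF+\sum_iF_if^i-\sum_{i,j}F_{ij}\,\partial v^i\partial v^j\Big).
\]
\end{lemma}
\begin{proof}
Put $Z_\e=\sigma_\e*\tZ$ and $v_\e=\sigma_\e*(\tZ v)/Z_\e$. Apply It\^o's formula to the function $(z,y)\mapsto zF(t,y/z)$ of $(Z_\e,Z_\e v_\e)$. Its Hessian in the direction $(z',y')$ is $z^{-1}F''[(y'-z'y/z)^{\otimes2}]$. With $F$ and its derivatives evaluated at $v_\e(x)$, and $d_\e(x,y)=v(y)-v_\e(x)$, we obtain
\begin{align*}
\cL(Z_\e F)(x)={}&Z_\e\partial_tF+F'\,\sigma_\e*(\tZ f)-Z_\e F''[(\partial v_\e)^{\otimes2}]
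+\int\sigma_\e(x-y)^2\frac{\tZ(y)^2}{Z_\e(x)}F''[d_\e^{\otimes2}]\dd y\\
&+\sqrt2\int\sigma_\e(x-y)\tZ(y)\big(F+F'd_\e\big)\xi(t,\dd y).
\end{align*}
For $|x-y|\le\e$ we have $|d_\e|\le\e m_\e(x)$, where $m_\e(x)=\e^{-1}\int_{x-\e}^{x+\e}|\partial v|$ is bounded in $L^2_{\rm loc}$. So the fourth term is $O(\e m_\e^2)$ and vanishes in $L^1_{\rm loc}$. By the continuity of $\tZ$,
\[
\partial v_\e(x)=\int\sigma_\e'(x-y)\frac{\tZ(y)}{Z_\e(x)}d_\e(x,y)\dd y=\sigma_\e*\partial v(x)+o(1)m_\e(x),
\]
which converges to $\partial v$ in $L^2_{\rm loc}$. After testing with $\varphi$, the stochastic integrand converges uniformly to $\sqrt2\,\tZ F(t,v)\varphi$. The other terms converge in $L^1_{\rm loc}$.
\end{proof}

\begin{lemma}\label{SHEuniq}
Two positive weak solutions of \eqref{SHE} whose logarithms start from the same $Z_0$ are indistinguishable. The same holds up to a stopping time.
\end{lemma}
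\begin{proof}
Let $Y$ be the difference, $\omega_t=p_{T+1-t}$, and $\tau=\inf\{t:\int_0^t\la Y_s^2,\omega_s\ra\dd s\ge n\}$, or its minimum with the given stopping time. Then $m(t)=\E[1_{t<\tau}\la Y_t^2,\omega_t\ra]$ is integrable on $[0,T]$. By \eqref{growth} the weak formulation holds from time $0$ on, and for Gaussian test functions. Thus for almost every $t\le T$ and $t'\in(t,T+1)$,
\[
p_{t'-t}*Y_t(x)=\sqrt2\int_0^t\!\!\int p_{t'-s}(x-y)Y_s(y)W(\dd s,\dd y).
\]
Use It\^o's isometry and $p_s^2\ls s^{-1/2}p_s$, integrate against $\omega_{t'}$, and let $t'\downarrow t$. This gives $m(t)\ls\int_0^t(t-s)^{-1/2}m(s)\dd s$, so $m=0$ almost everywhere. Now let $n\to\infty$.
\end{proof}

\section{Proof of the main results}\label{s:proof}

\subsection{Mapping to the stochastic heat equation}\label{s:map}

Let $h$ be an energy solution of order $a$. We may assume $2-\sqrt3<a<1/2$. Put
\[
w=h-\tih,\qquad G=\cL w,\qquad G^\e=2\tu^\e\partial w^\e+(\partial w^\e)^2.
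\]
Here $G^\e$ is not the mollification of $G$. Since $G-G^\e=\mathcal E^\e(h)-\mathcal E^\e(\tih)$,
\begin{equation}\label{E}
\|\eta_\ell*(G-G^\e)\|\ls\e^a\ell^{-3/2},\qquad\e\le\ell.
\end{equation}
We use this for finitely many $\eta$ only. The following two lemmas are proved in Section \ref{s:rem}.

\begin{lemma}\label{reg}
Almost surely $\partial w\in L^1_{\rm loc}(U)$, and
\[
\|w-\psi_\ell*w\|\ls\ell^{3/2-},\qquad\|\partial w(\cdot+z)-\partial w\|\ls|z|^{1/2-},\qquad\|(\partial w^\e)^2\|\ls\e^{0-}.
\]
\end{lemma}

\begin{lemma}\label{product}
Almost surely $\partial w\in L^2_{\rm loc}(U)$, and $\tZ w$ solves \eqref{SHE} with source $\tZ(\partial w)^2$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main} i) and ii)]
Apply Lemma \ref{chain} with $v=w$, $f=(\partial w)^2$ and $F=\exp$. The source cancels, so $\tZ e^w=e^{h-t/12}$ is a weak solution. This is i). By \eqref{mom}, $\E[\int Z_t^2e^{-cx^2}\dd x\,|\,\cF_0]\ls t^{-1/2}$ for $t\le T$. Hence $\log Z$ starts from $Z_0$, and ii) follows from Lemma \ref{SHEuniq}.
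\end{proof}

\subsection{Regularity of the difference}\label{s:rem}

We need a commutator estimate in the spirit of \cite{GIP}.

\begin{lemma}\label{comm}
Assume that $\partial w\in L^1_{\rm loc}$ and $\|\partial w(\cdot+z)-\partial w\|\ls|z|^s$ for some $s\in(0,1/2)$. Let $\theta$ be a kernel on $\R$ with $\|\theta\|_{L^1}\ls1$, with total variation $\ls r^{-1}$, and with support of radius $\ls r^{1-}$. Then for $\delta\le r$,
\[
\|\theta*(\tu^\delta\partial w^\delta)-(\theta*\tu^\delta)\partial w\|\ls\delta^{s-1/2-}.
\]
\end{lemma}
\begin{proof}
With $f=\tih^\delta$ and $g=\partial w^\delta$, we have to bound
\[
\int\theta(x-y)\,\partial f(y)\,(g(y)-\partial w(x))\dd y.
\]
Write $f=\sigma_r*f+\sum_{\delta\le q\le r}f_q$, where $f_q=(\sigma_{q/2}-\sigma_q)*f$ for $q>\delta$ and $f_\delta=f-\sigma_\delta*f$. Then $|f_q|\ls q^{1/2-}$ and $|\partial f_q|\ls q^{-1/2-}$. The term $\sigma_r*f$ contributes $r^{-1/2-}r^{s-}$. In the term with $f_q$, replace $g$ by $\sigma_q*g$ at a cost $q^{-1/2-}q^s$, and integrate by parts in $y$. As $\|\partial\sigma_q*g\|\ls q^{s-1}$, the result is $\ls q^{1/2-}(r^{s-1-}+q^{s-1})\ls q^{s-1/2-}$. The sum over $q$ is dominated by $q=\delta$.
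\end{proof}

\begin{proof}[Proof of Lemma \ref{reg}]
Let $\Gamma$ be the set of $\gamma\in(0,3/2]$ such that $\|\eta_\ell*G\|\ls\ell^{-1/2-\gamma}$ for the kernels $\eta$ of Lemma \ref{schauder}. It is an interval, and it contains $3/2$ because $w$ is locally bounded. Let $\gamma\in\Gamma\setminus\{1/2\}$, so that Lemma \ref{schauder} applies with $\beta=3/2-\gamma$. We claim that for every $\eta$,
\begin{equation}\label{lin}
\|\eta_\ell*(\tu^\delta\partial w^\delta)\|\ls\delta^{-\gamma-}+\ell^{-1/2-},\qquad\delta\le\ell.
\end{equation}
For $\gamma>1/2$ this follows from $|\tu^\delta|\ls\delta^{-1/2-}$ and $\|\partial w^\delta\|\ls\delta^{1/2-\gamma-}$. For $\gamma<1/2$, apply Lemma \ref{comm} with $s=1/2-\gamma$ and $r=\ell$ to each time slice $\theta$ of $\ell^2\eta_\ell$, and use $|\theta*\tu^\delta|\ls\ell^{-1/2-}$.

Now take $\eta\ge0$ with $\int\eta=1$ and a fixed $\ell_0$. Since the square is nonnegative, \eqref{E} and \eqref{lin} give
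\begin{equation}\label{quad}
\|(\partial w^\delta)^2\|\le\|\eta_{\ell_0}*(\partial w^\delta)^2\|\le\|\eta_{\ell_0}*G^\delta\|+2\|\eta_{\ell_0}*(\tu^\delta\partial w^\delta)\|\ls\delta^{-\gamma-}.
\end{equation}
Combining \eqref{E}, \eqref{lin} and \eqref{quad}, we obtain
\[
\|\eta_\ell*G\|\ls\delta^a\ell^{-3/2}+\delta^{-\gamma-}+\ell^{-1/2-},\qquad\delta\le\ell.
\]
The choice $\gamma=3/2$, $\delta=\ell$ shows that $\gamma_*:=\inf\Gamma\le1$. Suppose that $\gamma_*>0$. For $\gamma$ slightly larger than $\gamma_*$ we have $a+\gamma<3/2$, so we may take $\delta\approx\ell^{3/(2a+2\gamma)}$. Letting $\gamma\downarrow\gamma_*$ we find
\[
\frac12+\gamma_*\le\frac{3\gamma_*}{2(a+\gamma_*)},\qquad\text{that is,}\qquad2\gamma_*^2-2(1-a)\gamma_*+a\le0.
\]
The discriminant of this polynomial is $4(a^2-4a+1)$, which is negative for $2-\sqrt3<a<1/2$. Hence $\gamma_*=0$, and the claims follow from Lemma \ref{schauder} and \eqref{quad}.
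\end{proof}

\begin{proof}[Proof of Lemma \ref{product}]
Fix $\varphi\in C_c^\infty(U)$. Let $\ell=\e^2$ and $\bar w=\psi_\ell*w^\e$, which is smooth and adapted. Use \eqref{weak} for $\tZ$ with the test function $\check\rho_\e*(\varphi\bar w)$, where $\check\rho_\e(x)=\rho_\e(-x)$. Since $\cL^*(\varphi\bar w)=\bar w\cL^*\varphi-\varphi\cL\bar w-2\partial(\varphi\partial\bar w)$, we get
\begin{equation}\label{id}
\la\tZ^\e\bar w,\cL^*\varphi\ra-\sqrt2\int\tZ\,\check\rho_\e*(\varphi\bar w)\,\dd W=\la\varphi\tZ^\e,\psi_\ell*\rho_\e*G\ra-2\la\varphi\,\partial\tZ^\e,\partial\bar w\ra.
\end{equation}
The left hand side converges in probability to $\la\tZ w,\cL^*\varphi\ra-\sqrt2\int\tZ w\varphi\,\dd W$. We treat the right hand side pathwise. Let $\Phi=e^{\tih^\e-t/12}$. Then
\[
\tZ^\e(x)-\Phi(x)=\Phi(x)\int\rho_\e(x-y)\big(e^{\tih(y)-\tih^\e(x)}-1\big)\dd y=O(\e^{1-}),
\]
because the linear term of the exponential integrates to zero.

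\emph{The gradient term.} By Lemma \ref{reg}, $\|\partial\bar w-\partial w^\e\|\ls\e^{-1}\ell^{3/2-}$, while $|\partial\tZ^\e|\ls\e^{-1/2-}$. So we may replace $\bar w$ by $w^\e$. Also $\|\partial^2w^\e\|\ls\e^{-1/2-}$, so an integration by parts gives $|\la\varphi\,\partial(\tZ^\e-\Phi),\partial w^\e\ra|\ls\e^{1/2-}$. As $\partial\Phi=\Phi\tu^\e$,
\begin{equation}\label{second}
\la\varphi\,\partial\tZ^\e,\partial\bar w\ra=\la\varphi\Phi,\tu^\e\partial w^\e\ra+o(1).
\end{equation}

\emph{The drift term.} Let $D=\psi_\ell*(\rho_\e*G-G^\e)$. We first show that $\|D\|\ls\e^{0-}$. Take $\delta=\e^{20}$. Since $a>1/4$, \eqref{E} gives $\|\psi_\ell*\rho_\e*(G-G^\delta)\|\ls\e^2$. It remains to bound $\rho_\e*G^\delta-G^\e$. Its quadratic terms are $\ls\e^{0-}$ by Lemma \ref{reg}. Its other terms are twice
\[
\big[\rho_\e*(\tu^\delta\partial w^\delta)-(\rho_\e*\tu^\delta)\partial w\big]+(\rho_\e*\tu^\delta-\tu^\e)\partial w+\tu^\e(\partial w-\partial w^\e).
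\]
These three summands are bounded by $\delta^{0-}$ (Lemma \ref{comm}), by $\e^{-1}\delta^{1/2-}$, and by $\e^{-1/2-}\e^{1/2-}$. This proves the bound on $D$.

Next let $r\approx\e^{1/10}$. By \eqref{E} and the local boundedness of $w$, we have $\|\psi_r*D\|\ls\e^ar^{-3/2}+\e^{1-}r^{-3}\to0$. The functions $\varphi\tZ^\e$ are uniformly H\"older continuous of every order below $1/2$. Therefore
\[
|\la\varphi\tZ^\e,D\ra|\ls r^{1/2-}\|D\|+\|\psi_r*D\|\to0.
\]
Finally $\|G^\e\|\ls\e^{-1/2-}$, so $\la\varphi\tZ^\e,\psi_\ell*G^\e\ra$ differs from $\la\varphi\Phi,G^\e\ra$ by $O((\ell^{1/2-}+\e^{1-})\e^{-1/2-})=o(1)$.

Together with \eqref{second}, this shows that the right hand side of \eqref{id} equals $\la\varphi\Phi,(\partial w^\e)^2\ra+o(1)$. So this quantity converges in probability, and it is almost surely bounded along a subsequence. Taking $\varphi\ge0$, weak compactness gives $\partial w\in L^2_{\rm loc}$. Then $\partial w^\e\to\partial w$ in $L^2_{\rm loc}$, and the limit is $\la\varphi\tZ,(\partial w)^2\ra$.
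\end{proof}

\subsection{Existence}\label{s:exist}

We will show that $Z$ is locally absolutely continuous with respect to the stationary solution. The next lemma is a local version of a known phenomenon, see \cite[Corollary 1.13]{H} and \cite{OW}.

\begin{lemma}\label{ratio}
If $Z$ is a weak solution of \eqref{SHE} on $U$ and $v=Z/\tZ$, then $\partial v$ is continuous.
\end{lemma}
\begin{proof}
Suppose that $v$ is locally $\beta$-H\"older for some $\beta\in[0,1)$, as is the case for $\beta=0$. Fix $\eta$. For $z=(t,x)$ let $z_-=(t-c\ell^2,x)$, with $c$ so large that $z_-$ precedes the support of $\eta_\ell(z-\cdot)$. After that time $Y=Z-v(z_-)\tZ=\tZ(v-v(z_-))$ solves \eqref{SHE}. So $\eta_\ell*\cL Y(z)$ is a stochastic integral with quadratic variation $\ls\ell^{2\beta-3}$. By the exponential martingale inequality and the Borel--Cantelli lemma, it is $\ls\ell^{\beta-3/2-}$ for all $z$ in a compact part of the grid $(\ell^{10}\mathbb Z)^2$.

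On the other hand $\eta_\ell*\cL Y=\ell^{-2}(\cL\eta)_\ell*Y$, and freezing $\tZ$ at $z$ gives
\[
\eta_\ell*\cL Y(z)=\tZ(z)\,\eta_\ell*\cL v(z)+O(\ell^{\beta-3/2-}).
\]
Thus $|\eta_\ell*\cL v|\ls\ell^{\beta-3/2-}$ on the grid. The bound extends to all points, since $\eta_\ell*\cL v$ has Lipschitz constant $O(\ell^{-4})$. By Lemma \ref{schauder} the regularity of $v$ improves by $1/2-$. Three rounds give $3/2-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} iii)]
The initial condition was checked in Section \ref{s:map}. Fix a compact rectangle $K\subset(0,T)\times\R$ and a slightly larger one $K'$. Let $Z'$ be the solution started from $e^{-x^2}$, and put $v=Z/\tZ$, $v'=Z'/\tZ$. Interpolating \eqref{mom} with the usual uniform $L^p$ bounds on the increments of $Z'$, Kolmogorov's criterion gives $\sup_{t\le T}Z'_t(x)\le Ce^{-cx^2}$ with a random $C$. Since $\tih$ grows at most linearly, $v'\to0$ as $|x|\to\infty$, uniformly in $t\le T$.

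Choose smooth functions $\theta,\chi_n$ with values in $[0,1]$. Let $\theta(t)$ vanish near $0$ and equal $1$ at the times of $K'$. Let $\chi_n$ vanish below $1/(2n)$ and equal $1$ above $1/n$. Define
\[
\hat Z=\tZ\big(1+\theta(t)\chi_n(v')(v-1)\big)>0.
\]
By Lemmas \ref{ratio} and \ref{chain}, $\hat Z$ solves \eqref{SHE} with a source $\hat Zf$. On $[0,T]\times\R$, the adapted field $f$ is almost surely bounded, and $f=0$ and $\hat Z=\tZ$ for small $t$ and for large $|x|$. On the event $\{v'>1/n\text{ on }K'\}$ we have $\hat Z=Z$ and $f=0$ on $K'$.

Let $\tau$ be the first time at which $\int_0^t\!\int f^2$ reaches $m$, capped at $T$. By Girsanov's theorem, $\hat W_t=W_t+2^{-1/2}\int_0^{t\wedge\tau}f_s\dd s$ is a white noise under a measure $\mathbb Q\sim\P$ which agrees with $\P$ on $\cF_0$. By Lemma \ref{SHEuniq}, $\hat Z$ coincides until $\tau$ with the stationary solution driven by $\hat W$, which satisfies \eqref{refest} under $\mathbb Q$. Consider
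\[
A=\{v'>1/n\text{ on }K'\}\cap\{\tau=T\}\cap\{\dd\P/\dd\mathbb Q\le k\}.
\]
On $A$, the quantities $B$ and $B^\e$ in \eqref{GJ} are the same for $(\log Z+t/12,W)$ as for that solution, if $\e$ is small. So \eqref{GJ} holds. Choosing $n$, then $m$, then $k$ large makes $\P(A)$ as close to $1$ as we wish.
\end{proof}

\subsection{Proof of Theorem \ref{burgers}}\label{s:burgers}

Derivatives of Schwartz functions are dense in $L^2(\R)$. Hence $W_t(-\partial\varphi)=M_t(\varphi)/\sqrt2$ extends by isometry to a white noise in the filtration of $u$. Define $B^\e$ with $u$ in place of $\partial h$. By \eqref{static} it is continuous in the test function with respect to the $L^2$ norm, so (b) extends from $-\partial\varphi$ to all test functions. Thus $B=\lim B^\e$ exists and satisfies \eqref{GJ} with $A=\Omega$. As in Proposition \ref{ref}, $\|B_{s,t}(\varphi)\|_{L^2(\P)}\ls(t-s)^{3/4}\|\varphi\|_{L^2}$.

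Let $h_t$ be the primitive of $u_t$ with
\[
h_t(\sigma)=-\int_0^tu_s(\sigma')\dd s+B_{0,t}(\sigma)+\sqrt2W_t(\sigma).
\]
Every test function is a multiple of $\sigma$ plus a derivative, so $B$ is the drift of $h$.

It remains to find a continuous version of $h$. Let $|\cdot|_R$ be the supremum norm on $[-R,R]$, and $r\approx(t-s)^{1/32}$. Since $h_t-h_t(0)$ is a Brownian motion, $\P(|h_t-\sigma_r*h_t|_R>r^{1/3})$ is smaller than any power of $r$. By the equation, $\sigma_r*(h_t-h_s)$ is the sum of two drift terms and a noise term. By Sobolev embedding, the norms $|\cdot|_R$ of the drift terms have second moment $\ls r^{-6}(t-s)^{3/2}$, and that of the noise term has fourth moment $\ls r^{-6}(t-s)^2$. Therefore
\[
\P(|h_t-h_s|_R>5r^{1/3})\ls r^{-8}(t-s)^{3/2}\ls(t-s)^{5/4}.
\]
Kolmogorov's chaining argument gives a version that is continuous on $\R_+\times\R$. It satisfies \eqref{growth}, because $h_t(0)$ is locally bounded and $\E e^{2(h_t(x)-h_t(0))}=e^{2|x|}$. By Lemma \ref{implies} and Theorem \ref{main}, $h=\log Z+t/12$ with $Z_0=e^{h_0}$. So $u$ has the law of $\tu$. \qed

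\section{Non-uniqueness below the critical order}\label{s:sharp}

Here we prove Theorem \ref{sharp}, with the convention $\hat f(k)=\int e^{-ikx}f(x)\dd x$. Let $\hat\rho$ be smooth and even, equal to $1$ on $[-1,1]$ and to $0$ outside $[-5/4,5/4]$. All fields below have polynomial growth, so we ignore the cutoff of $\rho_\e$. Let $\chi\ne0$ be a real Schwartz function with spectrum in $\{2/3\le|k|\le3/4\}$. For dyadic $\e$ and $r$,
\begin{equation}\label{gap}
\rho_\e*\chi(\cdot/r)=1_{\e\le r}\,\chi(\cdot/r).
\end{equation}
Let $\theta$ be a smooth probability density supported in $(0,1)$.

Put $\gamma=(\sqrt3-1)/2$. The number $b_0=1+1/(2\gamma)$ satisfies $(1/2+\gamma)/b_0=\gamma$ and $(1-\gamma)/b_0=2-\sqrt3$. Given $a<2-\sqrt3$, we can therefore choose $b>b_0$ and $\kappa>0$ with
\begin{equation}\label{param}
\max\Big\{\frac{1/2+\gamma+8\kappa}b,\frac13\Big\}<\gamma-2\kappa,\qquad ab<1-\gamma-3\kappa.
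\end{equation}
Fix an integer $N>4/\kappa$ and a small $r_1$, and let $r_{n+1}\approx r_n^b$ and $s_n\approx r_n^{2/3}$ be dyadic. The second solution will be $h=\tih+w$, with $w=\sum_{n\ge0}w_n$ and $w_0=t\cos x$. We write $w_{<n}$, $w_{\le n}$ for partial sums.

\subsection{The perturbations}

Let $n\ge1$, $r=r_n$ and $\tau=r^{2+8\kappa}$. Put $x_i=ir$, $t_j=j\tau$ and $C_{ij}=[t_j,t_{j+1})\times[x_i,x_{i+1})$, for $i\in\mathbb Z$ and $j\ge0$. We set
\[
w_n=\sum_{i,j}w_{ij},\qquad w_{ij}=c_{ij}\,\theta\Big(\frac{t-t_j}\tau\Big)\chi\Big(\frac{x-y_{ij}}r\Big).
\]
The position $y_{ij}$ is the first maximizer of $|g(t_j,\cdot)|$ among $x_{i+1},\dots,x_{i+N}$, where $g(t,y)=2\tu_t\big(\partial[\chi((\cdot-y)/r)]\big)$. By \eqref{gap},
\[
m_{ij}:=\iint2\tu^r\partial w_{ij}=c_{ij}\int\theta\Big(\frac{t-t_j}\tau\Big)g(t,y_{ij})\dd t.
\]
The amplitudes are chosen so that these masses cancel the error
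\[
f_n=\cL w_{<n}-2\tu^{s_n}\partial w_{<n}-(\partial w_{\le n})^2,
\]
with a delay of one time step. Define recursively in $j$
\[
e_{i0}=0,\qquad c_{ij}=\frac{e_{ij}}{\tau g(t_j,y_{ij})},\qquad e_{i,j+1}=e_{ij}-m_{ij}+\int_{C_{ij}}f_n,
\]
except that $c_{ij}=0$ if the quotient is undefined or exceeds $r^{3/2-\gamma}$ in modulus. Then $w_n$ is smooth, adapted, and zero at $t=0$. With deterministic constants,
\begin{equation}\label{wn}
|w_n|\ls r^{3/2-\gamma},\qquad|\partial w_n|\ls r^{1/2-\gamma},\qquad|\cL w_n|\ls r^{-1/2-\gamma-8\kappa}.
\end{equation}
If $r_1$ is small, then $|w-w_0|\le1/2$.

\begin{lemma}\label{cancel}
Almost surely, on compact sets, for all large $n$ and all small $\ell$,
\[
|\eta_\ell*(f_n-2\tu^r\partial w_n)|\ls r^{1-\gamma-}\ell^{-3/2}.
\]
\end{lemma}
\begin{proof}
We work in a large compact rectangle $[0,T]\times[-R,R]$. By \eqref{wn} and \eqref{param}, $F:=\sup|f_n|\ls r^{-\gamma+2\kappa}$.

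The vector $(r^{1/2}g(t_j,x_{i+k}))_{1\le k\le N}$ is Gaussian with a fixed covariance. It is nondegenerate, since translates of $\chi'$ are linearly independent. So $\P(|g(t_j,y_{ij})|<r^{-1/2+\kappa})\ls r^{\kappa N}$. There are $O(r^{-3-8\kappa})$ cells, so by the Borel--Cantelli lemma $|g(t_j,y_{ij})|\ge r^{-1/2+\kappa}$ for all of them once $n$ is large. By Proposition \ref{ref}, $g(\cdot,y_{ij})$ varies on $[t_j,t_{j+1}]$ by at most $O(r^{-1}\tau^{1/4-})=O(r^{-1/2+2\kappa-})$. For large $n$ this is less than $|g(t_j,y_{ij})|/2$.

If $|e_{ij}|\le2r\tau F$, then the quotient defining $c_{ij}$ is $O(r^{3/2-\gamma+\kappa})$ and the exception does not occur. Hence $|e_{ij}-m_{ij}|\le|e_{ij}|/2$, and so $|e_{i,j+1}|\le2r\tau F$. By induction $|e_{ij}|\ls r^{1-\gamma}\tau$.

For $\ell<r$ the claim follows from $|f_n|+|\tu^r\partial w_n|\ls r^{-\gamma-}$. For $\ell\ge r$ let $\phi=\eta_\ell(z-\cdot)$. In the integrals of $\phi$ against $1_{C_{ij}}f_n$ and against $2\tu^r\partial w_{ij}$, replace $\phi$ by $\phi(t_j,x_i)$. Both functions are $O(r^{-\gamma-})$, are supported in $[t_j,t_{j+1}]$, and decay rapidly in $|x-x_i|/r$. So the total cost is $O(r^{-\gamma-}r/\ell)$. What remains is
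\[
\sum_{i,j}\phi(t_j,x_i)(e_{i,j+1}-e_{ij})=\sum_{i,j}\big(\phi(t_{j-1},x_i)-\phi(t_j,x_i)\big)e_{ij}=O(r^{-\gamma}\tau\ell^{-2}).
\]
Both bounds are $\ls r^{1-\gamma-}\ell^{-3/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}

Define $G$ and $G^\e$ as in Section \ref{s:map}, and let $r_{n+1}<\e\le r_n$ with $n$ large. By \eqref{gap} we have $w^\e=w_{\le n}$, so
\[
G-G^\e=\sum_{m\ge n}\cL w_m+(f_n-2\tu^{r_n}\partial w_n)-2(\tu^\e-\tu^{s_n})\partial w_{<n}-2(\tu^\e-\tu^{r_n})\partial w_n.
\]
By \eqref{wn},
\[
|\eta_\ell*\cL w_m|\ls\min\{r_m^{3/2-\gamma}\ell^{-2},\,r_m^{-1/2-\gamma-8\kappa}\}\le r_m^{1-\gamma-2\kappa}\ell^{-3/2}.
\]
The second term is bounded by Lemma \ref{cancel}.

The last two terms are sums of pieces $(\tu^{q/2}-\tu^q)\partial w_{<n}$ with $q\le s_n\le r_{n-1}$, and $(\tu^{q/2}-\tu^q)\partial w_n$ with $q\le r_n$. Each piece is $O(q^{-1/2-})$, with a linear weight in $x$, and has spatial spectrum in $\{1/(4q)\le|k|\le4/q\}$. It is thus the second derivative of a function of size $q^{3/2-}$. Its convolution with $\eta_\ell$ is $\ls\min\{q^{-1/2-},q^{3/2-}\ell^{-2}\}\le q^{1-}\ell^{-3/2}$. These terms contribute $r_n^{2/3-}\ell^{-3/2}$ in total, and $2/3>1-\gamma$.

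Altogether, by \eqref{param},
\[
|\eta_\ell*(G-G^\e)|\ls r_n^{1-\gamma-3\kappa}\ell^{-3/2}\ls\e^a\ell^{-3/2}.
\]
The finitely many remaining pairs $\e\le\ell$ only affect the constant. Since $\tih$ has order $a$, so does $h$. Both start from $\tZ_0$. Their laws differ, because $\E[h(1,0)-h(1,\pi)]\ge1$ while the same expectation for $\tih$ is $0$. \qed

\appendix
\section{The periodic case}\label{s:app}

We prove Theorem \ref{stat}; in this appendix $\e$ need not be dyadic. The plan is to construct two wild invariant densities $1\pm\frac12\tanh f$ with respect to the law $\mu$ of the mean-zero white noise, and to mix the corresponding processes.

Let $e_p=e^{2\pi ipx}$ and $\hat u_p=u(e_{-p})$, with $\hat u_0=0$. Let $D$ be the Malliavin derivative and $\la\cdot,\cdot\ra$ the bilinear pairing on $\T$. Polynomials depend on finitely many $\hat u_p$. The operator
\[
J_u\varphi=\tfrac23\big(\partial(u\varphi)+u\,\partial\varphi\big)
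\]
is antisymmetric, and $J_uu=\partial u^2$ for smooth $u$. For a polynomial $f$, an integer $p\ne0$ and a bounded sequence $m$, put
\[
R_f(p)=\la Df,-\Delta e_p+J_ue_p\ra,\qquad T_f(p,m)=p\sum_lm_l\,\widehat{Df}(l)\,\hat u_{-p-l}.
\]
Define the seminorms
\[
|f|_R=\sup_pp^{-2}\|R_f(p)\|_{L^2(\mu)},\qquad|f|_T=\sup_p\sup_{\|m\|_\infty\le1}p^{-2}\|T_f(p,m)\|_{L^2(\mu)}.
\]
They are finite, since for fixed $f$ both $R_f(p)$ and $T_f(p,m)$ are $O(|p|)$ in every $L^q(\mu)$, $q<\infty$.

\begin{lemma}\label{step}
There is $C>0$ such that for every real polynomial $f$ and every $\delta>0$ there is a real polynomial $g$ with $\|g\|_{L^2(\mu)}\le\delta$, $|f+g|_R\le\delta$ and $|g|_T\le C|f|_R+\delta$.
\end{lemma}
\begin{proof}
Choose $M$ with $p^{-2}\|R_f(p)\|_{L^2(\mu)}\le\delta/2$ for $|p|>M$. Let $\theta$ be an even smooth probability density supported in $\{1\le|x|\le2\}$. For $0<|q|\le M$ and a large integer $k$ put
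\[
Q_q=\frac1k\sum_l\theta\Big(\frac{2l-q}{2k}\Big)\hat u_l\hat u_{q-l},\qquad\text{so that}\qquad DQ_q=\frac2k\sum_l\theta\Big(\frac{2l-q}{2k}\Big)\hat u_{q-l}\,e_{-l}.
\]
The following $O$-terms are in $L^2(\mu)$, hence in $L^4(\mu)$ by hypercontractivity, uniformly in $p$ and $\|m\|_\infty\le1$. We have $Q_q=O(k^{-1/2})$ and $\la DQ_q,\Delta e_p\ra=O(p^2/k)$. Moreover
\[
\la DQ_q,J_ue_p\ra=\frac{8\pi i}{3k}\sum_l\theta\Big(\frac{2l-q}{2k}\Big)(l+p)\,\hat u_{q-l}\hat u_{l-p}.
\]
Symmetrize the coefficient under $l\mapsto p+q-l$, which exchanges the two Gaussian factors. With $x=(2l-q)/(2k)$ and $x'=x-p/k$ it becomes
\[
\tfrac k2\big(x\theta(x)-x'\theta(x')\big)+\tfrac12\big(p+\tfrac q2\big)\big(\theta(x)+\theta(x')\big).
\]
This is $O(|p|)$ and is nonzero for $O(k)$ values of $l$. So the sum deviates from its mean by $O(|p|k^{-1/2})$. The mean vanishes unless $p=q$. In that case $x\mapsto-x'$ is the identity on the set of values of $x$ after reindexing, the first part sums to zero, and a Riemann sum gives $4\pi iq+O(1/k)$. Thus
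\[
R_{Q_q}(p)=4\pi iq\,1_{p=q}+O(p^2k^{-1/2}).
\]
In the same way, without symmetrizing, $T_{Q_q}(p,m)=c\,q1_{p=q}+O(|p|k^{-1/2})$, with a deterministic $c$ such that $|c|\le3$ for large $k$. Now set
\[
g=-\sum_{0<|q|\le M}\frac{R_f(q)\,Q_q}{4\pi iq}.
\]
This is real and $O(k^{-1/2})$. By the Leibniz rule, $R_g(p)=-R_f(p)1_{|p|\le M}+O(p^2k^{-1/2})$ and $\|T_g(p,m)\|_{L^2(\mu)}\le\|R_f(p)\|_{L^2(\mu)}+O(|p|k^{-1/2})$. It suffices to take $k$ large.
\end{proof}

Start from the standard Gaussian $f_0=g_0=u(\sqrt2\cos2\pi x)$ and apply the lemma repeatedly with $\delta=2^{-n}/100$. We obtain polynomials $f_n=g_0+\dots+g_n$ with
\[
f_n\to f\ \text{in }L^2(\mu),\qquad|f_n|_R\to0,\qquad\sum_j|g_j|_T<\infty,\qquad\|f-f_0\|_{L^2(\mu)}\le\tfrac1{50}.
\]
Since $\int f_0\tanh f_0\,\dd\mu>1/2$, the last bound gives $c_0:=\frac12\int f_0\tanh f\,\dd\mu>0$.

\begin{proof}[Proof of Theorem \ref{stat}]
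Fix a sign and put $\varrho=1\pm\frac12\tanh f_n$. Choose $N=N_n\to\infty$ such that $f_n$ depends only on the modes $|p|\le N$. Let $H_N$ be the space of real mean-zero trigonometric polynomials of degree at most $N$, and $\Pi_N$ the projection onto it. Let $\nu$ be the Lebesgue density on $H_N$ of $\varrho$ times the standard Gaussian measure. Consider the generator
\begin{align*}
\mathcal GF&=\nu^{-1}\operatorname{div}\big(\nu\,(-\Delta+\Pi_NJ_u)DF\big)\\
&=L_0F+\la\partial u^2,DF\ra+\la D\log\varrho,(-\Delta+J_u)DF\ra,
\end{align*}
where $L_0$ is the generator of the linear part of \eqref{SBE} on $H_N$. The second line uses the antisymmetry of $J_u$ and $\sum_\phi J_\phi\phi=\partial\sum_\phi\phi^2=0$, with the sum over the real Fourier basis of $H_N$. The coefficients are smooth and $\nu$-integrable. So there is a non-explosive stationary diffusion $u^n$ with marginal $\nu$, and its time reversal has the same generator with $-J$ in place of $J$ \cite{St}. It satisfies the decomposition in (c) for test functions in $H_N$, with the drift
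\[
\cA^n_t(e_p)=\int_0^t\big(\la\partial u^2,e_p\ra+\alpha R_{f_n}(p)\big)(u^n_s)\dd s,\qquad0<|p|\le N.
\]
Here $D\log\varrho=\alpha Df_n$, so $|\alpha|\le1$. Note that $R_{f_n}$ and $T_{g_j}$, $j\le n$, are affine in the modes above $N$. Setting these modes to zero is a conditional expectation and does not increase $L^2$ norms.

Let $b^\e(u)=-\la(u^\e)^2,\partial e_p\ra$. With $l'=-p-l$ and $n_l=1-\widehat{\rho_\e}(l)\widehat{\rho_\e}(l')$, we have on $H_N$
\[
\la\partial u^2,e_p\ra-b^\e=L_0P,\qquad P=\frac{ip}{2\pi}\sum_l\frac{n_l}{l^2+l'^2}\hat u_l\hat u_{l'}.
\]
Since $|n_l|\ls\min\{1,\e(|l|+|l'|)\}$, we get $\int\|\partial DP\|_{L^2}^2\,\nu\ls p^2\e$. The symmetric part of $\mathcal G$ acts on $P$ as
\[
L_0P+\la D\log\varrho,-\Delta DP\ra=L_0P+\alpha T_{f_n}(p,m^\e),\qquad m^\e_l=\frac{4\pi i\,n_l\,l^2}{l^2+l'^2}.
\]
As in the It\^o trick of \cite{GJ13}, its time integral is half the sum of a forward and a backward martingale, each with bracket $2\int\|\partial DP\|_{L^2}^2\dd t$. Hence for $t>0$
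\begin{equation}\label{key}
\Big\|\sup_{s\le t}\Big|\cA^n_s(e_p)-\int_0^sb^\e(u^n_{s'})\dd s'\Big|\Big\|_{L^2(\P)}\ls|p|\,\e^{1/2}t^{1/2}+p^2t\,\big(|f_n|_R+\omega_p(\e)\big).
\end{equation}
Here $\omega_p(\e)=\sum_j|g_j|_T\max_{|l|\le d_j}|m^\e_l|$, and $d_j$ is the highest frequency in $g_j$. The function $\omega_p$ is bounded uniformly in $p$, and $\omega_p(\e)\to0$ as $\e\to0$ by dominated convergence.

We also have $\|b^\e\|_{L^2(\mu)}\ls|p|\e^{-1/2}$. Taking $\e=|t-s|^{1/2}$ and using stationarity gives
\[
\|\cA^n_t(e_p)-\cA^n_s(e_p)\|_{L^2(\P)}\ls p^2|t-s|^{3/4},\qquad|t-s|\le1.
\]
So $(u^n,\cA^n)$ is tight in $C(\R_+,H^{-4}(\T))^2$. Let $\P^\pm$ be a limit point. It is stationary with marginal $(1\pm\frac12\tanh f)\mu$, the martingale decomposition passes to the limit, and the last bound shows that $\cA(\varphi)$ has zero quadratic variation. The marginal densities are bounded, so $b^\e$ can be approximated by polynomials uniformly in $n$. Thus \eqref{key} holds in the limit, without the term $|f_n|_R$. Summing over $p$ against the Fourier coefficients of $\varphi$ and letting $\e\to0$ proves i) and ii) under $\P^\pm$.

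These properties are inherited by $\P=\frac12(\P^++\P^-)$, whose marginals are exactly $\mu$. Under $\P^\pm$ the variable $f_0(u_s)$ has mean $\pm c_0$. Therefore $\E[(\int_0^Tf_0(u_s)\dd s)^2]\ge c_0^2T^2$ under $\P$. For the energy solution of \cite{GP18}, the It\^o trick bounds this expectation by $O(T)$, because $f_0$ is an eigenfunction of $L_0$. The two laws are different.
\end{proof}

\end{document}
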